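\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{application}{Application}[section]

\title{A counterexample to the unlinking conjecture for normal samples,\\ with the exact range of degrees in which it holds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a standard normal vector $X$, the unlinking conjecture (U-conjecture) states that two polynomials $P(X)$ and $Q(X)$ are independent only if a rotation makes them functions of disjoint sets of coordinates (see [Kagan, Linnik and Rao, \textit{Characterization Problems in Mathematical Statistics} (1973) Wiley]). We show that the conjecture is false. Two explicit quadratic forms in $20$ variables have independent absolute values, although no linear change of coordinates separates their variables. This gives counterexamples for all degrees $p,q\ge3$. The range is exact, since the conjecture holds whenever one of the two degrees is at most $2$. We also show that a weaker conclusion is always valid, and deduce the conjecture when one of the statistics is symmetric. As an application of the counterexample, we obtain three polynomials in normal variables which are pairwise, but not mutually, independent.
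\end{abstract}

\section{Introduction}\label{sec1}

For a standard normal vector $X=(X_1,\ldots,X_n)$ and polynomials $g_1,g_2$, Parseval's identity for the Hermite system can be written as
\begin{equation}\label{eq:cov}
\Cov[g_1(X),g_2(X)]=\sum_{k\ge1}T_k(g_1,g_2),\qquad
T_k(g_1,g_2)=\sum_{|\alpha|=k}\frac{\E[\partial^\alpha g_1(X)]\,\E[\partial^\alpha g_2(X)]}{\alpha!};
\end{equation}
see \cite{HK,HP}. Afendras, Papadatos and Papathanasiou \cite{APP} derived the univariate case, and its counterparts for the other Pearson laws with finite moments, from the Stein-type identity
\begin{equation}\label{eq:stein}
\E[\pi_k(\xi)g(\xi)]=\E\bigl[w^k(\xi)g^{(k)}(\xi)\bigr].
\end{equation}
Here $\xi$ has density $f$, the quadratic $w$ is given by $w(x)f(x)=\int_{-\infty}^x(\E\xi-t)f(t)\dd t$, and $\pi_k=(-1)^k(w^kf)^{(k)}/f$ is the $k$th orthogonal polynomial.

Formula (\ref{eq:cov}) decides when two polynomial statistics are uncorrelated. To decide when they are \emph{independent} is an old problem in the theory of characterizations. Real polynomials $P$ and $Q$ on $\R^n$ are called \emph{unlinked} if, after an orthogonal change of coordinates, they depend on disjoint sets of variables. In that case $P(X)$ and $Q(X)$ are independent, and each term $T_k(P^i,Q^j)$ vanishes separately. The unlinking conjecture, or U-conjecture, of Kagan, Linnik and Rao \cite{KLR} asserts that there is no other source of independence:
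\begin{equation}\label{eq:U}
P(X)\text{ and }Q(X)\text{ are independent}\quad\Longrightarrow\quad P\text{ and }Q\text{ are unlinked}.
\end{equation}

For two polynomials of degree at most $2$, (\ref{eq:U}) is the Craig--Sakamoto theorem; see \cite{Craig,Laha}. Other early results are collected in \cite{KLR}. The conjecture was proved under various convexity assumptions by Bhandari and DasGupta \cite{BD}, Bhandari and Basu \cite{BB} and Harg\'e \cite{Harge}; see also \cite{HH}. When each polynomial lies in a single Wiener chaos, it follows from the independence criterion of \"Ust\"unel and Zakai \cite{UZ}; see also \cite{Kal,RS}. Malicet, Nourdin, Peccati and Poly \cite{MNPP} proved it for sums of squares of such polynomials. To our knowledge, the general case has remained open.

The main result of this paper is that (\ref{eq:U}) is false. Let $U_1,\ldots,U_{10}$ be independent standard normal vectors in $\R^2$, and put
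\begin{align}
Y&=\tfrac12|U_1|^2+\ip{U_2}{U_4}-\tfrac12|U_5|^2-\tfrac12|U_7|^2+\ip{U_7}{U_9},\label{eq:Y}\\
Z&=\tfrac12|U_2|^2+\ip{U_1}{U_3}-\tfrac12|U_6|^2-\tfrac12|U_8|^2+\ip{U_8}{U_{10}}.\label{eq:Z}
\end{align}
Both forms involve $U_1$ and $U_2$, and they are dependent. Nevertheless, we prove in Section \ref{sec2} that
\begin{equation}\label{eq:main}
\E[\cosh(sY)\cosh(tZ)]=\frac{1}{1-(2s-s^3)^2}\cdot\frac{1}{1-(2t-t^3)^2},\qquad |s|,|t|<\tfrac12 .
\end{equation}
It follows that $Y^2$ and $Z^2$ are independent, while they cannot be unlinked. Two additional variables give a counterexample for every pair of degrees $p,q\ge3$.

Sections \ref{sec3} and \ref{sec4} describe what remains true. The conjecture holds if one of the polynomials has degree at most $2$, whatever the degree of the other. Thus it is valid for the degrees $(p,q)$, in all dimensions, if and only if $\min\{p,q\}\le2$ (Theorem \ref{th:deg}). In any degree, each of two independent non-constant polynomials varies along some direction in which the other is constant (Theorem \ref{th:dir}), and this yields (\ref{eq:U}) when one of them is a symmetric function of the sample. These positive results rest on classical tools, exponential tilting and Laplace's method, and special cases of them may be known.

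In Section \ref{sec5} we disprove a purely probabilistic consequence of (\ref{eq:U}), namely that pairwise independent polynomials in $X$ are mutually independent. We also use (\ref{eq:stein}) to exhibit the cancellation in (\ref{eq:cov}) that underlies the counterexample. We do not determine the least $n$ for which (\ref{eq:U}) fails; our results place it between $3$ and $20$.

\section{Two quadratic forms with independent absolute values}\label{sec2}

All polynomials have real coefficients. For a polynomial $P$ on $\R^n$, we write $\partial_vP=\ip{v}{\nabla P}$ and
\begin{equation}\label{eq:V}
V(P)=\operatorname{span}\{\nabla P(x):x\in\R^n\},\qquad\text{so that}\qquad V(P)^\perp=\{v:\partial_vP\equiv0\}.
\end{equation}
Thus $P(x)$ depends only on the orthogonal projection of $x$ on $V(P)$. We shall also use the polynomials
\begin{equation}\label{eq:ah}
a(s,t)=1-s-t^2,\qquad h(s)=(1+s)(1+s-s^2)=1+2s-s^3,
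\end{equation}
and
\begin{equation}\label{eq:AH}
A(s,t)=a(s,t)a(-s,t)=(1-t^2)^2-s^2,\qquad H(s)=h(s)h(-s)=1-(2s-s^3)^2 .
\end{equation}
All four are positive for $|s|,|t|<1/2$. The counterexample rests on three lemmas.

\begin{lem}\label{le:V}
\textup{(a)} $P$ and $Q$ are unlinked if and only if $V(P)\perp V(Q)$.

\textup{(b)} If some invertible affine change of coordinates makes $P$ and $Q$ depend on disjoint sets of variables, then $V(P)\cap V(Q)=\{0\}$.

\textup{(c)} If $P$ and $Q$ are not identically zero, then $V(PQ)=V(P)+V(Q)$.
\end{lem}

\begin{proof}
The substitution $x=Ly+b$ replaces $V(P)$ by $L^{\mathsf T}V(P)$. Moreover, a polynomial depends only on the variables with indices in a set $I$ if and only if its space $V$ is contained in the span of the corresponding basis vectors. This gives (b) and the necessity in (a). For the sufficiency, complete an orthonormal basis of $V(P)$ to one of $\R^n$.

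For (c), fix $v$ and regard $P(x+tv)$ and $Q(x+tv)$ as polynomials in $t$ over the integral domain $\R[x]$. Their product has degree zero in $t$ exactly when both factors do. Hence $V(PQ)^\perp=V(P)^\perp\cap V(Q)^\perp$.
\end{proof}

\begin{lem}\label{le:mgf}
For $|s|,|t|<1/2$, the forms \textup{(\ref{eq:Y})} and \textup{(\ref{eq:Z})} satisfy
\begin{equation}\label{eq:mgf}
\E\,\mathrm{e}^{sY+tZ}=\frac{1}{h(s)\,a(s,t)}\cdot\frac{1}{h(t)\,a(t,s)}.
\end{equation}
\end{lem}

\begin{proof}
Let $U,U'$ be independent standard normal vectors in $\R^2$. Then $|U|^2/2$ is standard exponential. Integrating first over $U'$, we get
\begin{equation}\label{eq:pair}
\E\exp\bigl(\tfrac{b}{2}|U|^2+c\ip{U}{U'}\bigr)=\E\exp\bigl(\tfrac{b+c^2}{2}|U|^2\bigr)=\frac1{a(b,c)},\qquad b+c^2<1 .
\end{equation}
The variable $sY+tZ$ is a sum of six independent terms of this type, which involve
\[
(U_1,U_3),\qquad (U_2,U_4),\qquad U_5,\qquad (U_7,U_9),\qquad U_6,\qquad (U_8,U_{10}).
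\]
The corresponding values of $(b,c)$ are
\[
(s,t),\qquad (t,s),\qquad(-s,0),\qquad(-s,s),\qquad(-t,0),\qquad(-t,t).
\]
Since $a(-s,0)a(-s,s)=h(s)$, the product of the six factors is (\ref{eq:mgf}).
\end{proof}

\begin{lem}\label{le:K}
For $|s|,|t|<1/2$, define
\begin{equation}\label{eq:K}
K(s,t)=\frac12\biggl(\frac1{h(s)a(s,t)}+\frac1{h(-s)a(-s,t)}\biggr).
\end{equation}
Then
\begin{equation}\label{eq:KK}
K(s,t)=\frac{A(t,s)}{H(s)A(s,t)},\qquad\text{and hence}\qquad K(s,t)K(t,s)=\frac1{H(s)H(t)}.
\end{equation}
\end{lem}

\begin{proof}
The even and odd parts of $h(s)$ are $1$ and $2s-s^3$. Those of $a(s,t)$, as a function of $s$, are $1-t^2$ and $-s$. Therefore
\[
\tfrac12\bigl(h(s)a(s,t)+h(-s)a(-s,t)\bigr)=(1-t^2)-s(2s-s^3)=(1-s^2)^2-t^2=A(t,s).
\]
Putting (\ref{eq:K}) over the common denominator $H(s)A(s,t)$ gives the first formula. In the product $K(s,t)K(t,s)$, the factors $A(s,t)$ and $A(t,s)$ cancel.
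\end{proof}

\begin{theo}\label{th:main}
Let $Y$ and $Z$ be the quadratic forms \textup{(\ref{eq:Y})} and \textup{(\ref{eq:Z})} in $20$ independent standard normal variables.

\textup{(a)} Identity \textup{(\ref{eq:main})} holds, and $|Y|$ and $|Z|$ are independent.

\textup{(b)} The polynomials $Y^2$ and $Z^2$ are independent, but no invertible affine change of coordinates makes them depend on disjoint sets of variables. In particular, the U-conjecture is false for every $n\ge20$.

\textup{(c)} For all integers $p,q\ge3$, there are homogeneous polynomials of degrees $p$ and $q$ on $\R^{22}$ with the same two properties.
\end{theo}

\begin{proof}
(a) Let $\varepsilon,\eta$ be independent uniform random signs, independent of $U_1,\ldots,U_{10}$. The moment generating function of $(\varepsilon Y,\eta Z)$ is $\E[\cosh(sY)\cosh(tZ)]$, which is the average of (\ref{eq:mgf}) over the four points $(\pm s,\pm t)$. The first factor in (\ref{eq:mgf}) is even in $t$ and the second is even in $s$. The average is therefore $K(s,t)K(t,s)$, and (\ref{eq:main}) follows from Lemma \ref{le:K}. The joint moment generating function of $\varepsilon Y$ and $\eta Z$ is thus finite and factorizes in a neighborhood of the origin. Hence these variables are independent, and so are their absolute values $|Y|$ and $|Z|$.

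(b) Independence follows from (a). The form $Y$ is non-degenerate in the twelve coordinates of $U_1,U_2,U_4,U_5,U_7,U_9$, so $V(Y)$ is the corresponding coordinate subspace. Likewise, $V(Z)$ is the coordinate subspace of $U_1,U_2,U_3,U_6,U_8,U_{10}$. By Lemma \ref{le:V}(c),
\[
\dim\bigl(V(Y^2)\cap V(Z^2)\bigr)=\dim\bigl(V(Y)\cap V(Z)\bigr)=4,
\]
and Lemma \ref{le:V}(b) applies. For $n>20$, the remaining variables are left unused.

(c) Let $\xi,\zeta$ be two further independent standard normal variables, and put
\[
P=\begin{cases}\xi^{p-2}Y,&p\text{ odd},\\ \xi^{p-4}Y^2,&p\text{ even},\end{cases}
\qquad
Q=\begin{cases}\zeta^{q-2}Z,&q\text{ odd},\\ \zeta^{q-4}Z^2,&q\text{ even}.\end{cases}
\]
Set $\xi'=\xi\operatorname{sgn}Y$ and $\zeta'=\zeta\operatorname{sgn}Z$, noting that $YZ\ne0$ a.s. Given $U_1,\ldots,U_{10}$, the pair $(\xi',\zeta')$ is standard normal. By (a), the four variables $\xi',\zeta',|Y|,|Z|$ are therefore mutually independent. For either parity, $P$ is a function of $(\xi',|Y|)$ and $Q$ is a function of $(\zeta',|Z|)$, so $P$ and $Q$ are independent. Finally, Lemma \ref{le:V}(c) gives $V(P)\cap V(Q)\supseteq V(Y)\cap V(Z)\neq\{0\}$.
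\end{proof}

Note that $\E Y=\E Z=-1$. An example of this kind cannot be built from two centered quadratic forms, because two elements of the second Wiener chaos with uncorrelated squares are independent \cite{RS}. Note also that the conjecture is not rescued by requiring irreducibility: $Y^2+\xi$ and $Z^2+\zeta$ are irreducible, independent and not unlinked.

\section{The case of one quadratic statistic}\label{sec3}

Let $\xi=(\xi_1,\ldots,\xi_n)$ have independent normal coordinates with arbitrary means and with variances $v_1,\ldots,v_n>0$. After rescaling, (\ref{eq:cov}) gives, for any polynomial $g$,
\begin{equation}\label{eq:pars}
\E[g(\xi)^2]=\sum_\alpha\frac{v^\alpha}{\alpha!}\,\E^2[\partial^\alpha g(\xi)],\qquad v^\alpha=v_1^{\alpha_1}\cdots v_n^{\alpha_n}.
\end{equation}
Each term is a lower bound for the left-hand side, as in \cite{APP,HK}. We apply such a bound along the exponential family generated by $P$, which consists of normal laws when $P$ is quadratic.

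\begin{theo}\label{th:quad}
Let $P$ have degree at most $2$ and let $Q$ be any polynomial. If
\begin{equation}\label{eq:unc}
\Cov[P^k(X),Q^2(X)]=0,\qquad k=1,2,\ldots,
\end{equation}
then $P$ and $Q$ are unlinked. In particular, this holds if $P(X)$ and $Q(X)$ are independent.
\end{theo}

\begin{proof}
After a rotation, we may assume that
\[
P(x)=P(0)+\sum_{i=1}^n\bigl(\tfrac12\lambda_ix_i^2+\beta_ix_i\bigr).
\]
For small $|s|$ we have $\E[\mathrm{e}^{|sP(X)|}(1+Q^2(X))]<\infty$. Expanding the exponential and using (\ref{eq:unc}), we obtain
\begin{equation}\label{eq:tilt}
\frac{\E[\mathrm{e}^{sP(X)}Q^2(X)]}{\E\,\mathrm{e}^{sP(X)}}=\E[Q^2(X)].
\end{equation}
The left-hand side equals $\E[Q^2(\xi)]$, where the $\xi_i$ are independent normal variables with means and variances
\[
m_i(s)=\frac{s\beta_i}{1-s\lambda_i},\qquad v_i(s)=\frac1{1-s\lambda_i}.
\]
Let $I$ be the set of indices of the variables that occur in $Q$; we may assume that it is not empty. Each $\E[\partial^\alpha Q(\xi)]$ is a polynomial in the $m_i(s)$ and $v_i(s)$ with $i\in I$. It therefore extends to a real rational function $c_\alpha(s)$, whose poles can only be zeros of $1-s\lambda_i$ with $i\in I$. By (\ref{eq:pars}) and (\ref{eq:tilt}),
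\begin{equation}\label{eq:rat}
\sum_\alpha\frac{v(s)^\alpha}{\alpha!}\,c_\alpha(s)^2=\E[Q^2(X)],
\end{equation}
where the sum is finite and runs over multi-indices supported in $I$. This holds near $s=0$, and hence as an identity of rational functions.

Choose $j\in I$ with $|\lambda_j|$ maximal, and suppose that $\lambda_j\ne0$. For $s=\theta/\lambda_j$ with $0\le\theta<1$, we have $v_i(s)>1/2$ for all $i\in I$, and $v_j(s)=1/(1-\theta)$. In particular, all terms in (\ref{eq:rat}) are non-negative. Among the monomials of $Q$ that contain $x_j$, let $x^\alpha$ be one of largest degree. Then $\partial^\alpha Q$ is a non-zero constant $c$, and the corresponding term of (\ref{eq:rat}) is at least
\[
\frac{2^{-|\alpha|}c^2}{\alpha!\,(1-\theta)}.
\]
This is unbounded as $\theta\uparrow1$, a contradiction. Hence $\lambda_i=0$ for all $i\in I$.

Now (\ref{eq:tilt}) says that the polynomial $s\mapsto\E[Q^2(X+s\beta)]$ is constant, where $\beta=(\beta_1,\ldots,\beta_n)$. Write $Q(x+s\beta)=\sum_{l=0}^ds^lR_l(x)$ with $R_d\not\equiv0$. The coefficient of $s^{2d}$ in $\E[Q^2(X+s\beta)]$ is $\E[R_d^2(X)]>0$, so $d=0$. Thus $V(Q)^\perp$ contains $\beta$, as well as every basis vector $e_i$ with $\lambda_i\neq0$. These vectors span $V(P)$, and the result follows from Lemma \ref{le:V}(a).
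\end{proof}

Theorems \ref{th:main}(c) and \ref{th:quad} together settle the conjecture for each pair of degrees.

\begin{theo}\label{th:deg}
Let $p,q\ge1$. The implication \textup{(\ref{eq:U})} holds for all $n$ and all polynomials $P,Q$ on $\R^n$ of degrees $p,q$ if and only if $\min\{p,q\}\le2$.
\end{theo}

\section{Partial unlinking and symmetric statistics}\label{sec4}

In the counterexample, each of the two forms has some variables of its own. We now show that this cannot be avoided.

Fix a polynomial $P$ of degree $p\geq1$, and let $P_*$ be its homogeneous part of degree $p$. Let $\mathcal M$ be the compact set on which
\[
F(y)=P_*(y)^2\,\mathrm{e}^{-|y|^2/2}
\]
attains its maximum. In polar coordinates, one sees that $\mathcal M$ consists of the points $\sqrt{2p}\,v$, where $v$ maximizes $|P_*|$ on the unit sphere. For $k\ge1$, let $\nu_k$ be the probability measure with density proportional to
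\[
\rho_k(x)=P(x)^{2k}\,\mathrm{e}^{-|x|^2/2}.
\]

We need two lemmas. The first is familiar from the theory of differential operators with constant coefficients (cf.\ \cite{Hor}, Section 10.2); a proof is given in the Appendix.

\begin{lem}\label{le:transl}
Let $Q$ be a polynomial and let $(x_k)$ be a sequence in $\R^n$ for which $\int_{|z|\le1}Q(x_k+z)^2\dd z$ is bounded. Then $\dist(x_k,V(Q)^\perp)$ is bounded.
\end{lem}

\begin{lem}\label{le:laplace}
For every sufficiently small $\varepsilon>0$, there exist a constant $c>0$ and, for all large $k$, Borel sets $G_k\subseteq\{x:\dist(x/\sqrt k,\mathcal M)\le\varepsilon\}$ such that $\nu_k(G_k)\ge1/2$ and
\begin{equation}\label{eq:flat}
\rho_k(x+z)\ge c\,\rho_k(x),\qquad x\in G_k,\ |z|\le1 .
\end{equation}
\end{lem}

\begin{proof}
Let $D$ and $D'$ be the closed neighborhoods of $\mathcal M$ of radii $\varepsilon$ and $2\varepsilon$, with $\varepsilon$ so small that $P_*$ has no zero in $D'$. Put
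\[
P_k(y)=k^{-p/2}P(\sqrt k\,y),\qquad F_k(y)=P_k(y)^2\,\mathrm{e}^{-|y|^2/2}.
\]
The coefficients of $P_k$ converge to those of $P_*$. Hence $F_k\to F$ uniformly on $\R^n$, and $|P_k|$ is bounded away from zero on $D'$ for large $k$. Under $\nu_k$, the variable $y=x/\sqrt k$ has density proportional to $F_k^k$.

Choose $m_1,m_2$ with $\sup_{\R^n\setminus D}F<m_1<m_2<\max F$. For large $k$, we have $F_k\le m_1$ outside $D$, and $F_k\ge m_2$ on a fixed ball. Thus, for any polynomials $R_k$ with bounded degrees and coefficients,
\begin{equation}\label{eq:tail}
\frac{\int_{\R^n\setminus D}|R_k|P_k^{-2}F_k^k\dd y}{\int_{\R^n}F_k^k\dd y}
\le C\,\frac{m_1^{k-1}}{m_2^k}\int_{\R^n}|R_k(y)|\,\mathrm{e}^{-|y|^2/2}\dd y\longrightarrow0 .
\end{equation}
The choice $R_k=P_k^2$ shows that $\nu_k(\sqrt k\,D)\to1$.

Let $\Phi_k=\log\rho_k$, defined outside the null set $\{P=0\}$. Its Hessian is
\begin{equation}\label{eq:hess}
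\nabla^2\Phi_k(x)=2\,(\nabla^2\log|P_k|)(x/\sqrt k)-\mathrm{Id},
\end{equation}
and this is bounded on $\sqrt k\,D'$, uniformly for large $k$. Write $\Delta$ for the Laplacian. We have $\int\Delta\rho_k\dd x=0$ and $\Delta\rho_k=\rho_k\Delta\Phi_k+\rho_k|\nabla\Phi_k|^2$, where each of the last two terms is a polynomial times $\mathrm{e}^{-|x|^2/2}$. Consequently,
\[
\int|\nabla\Phi_k|^2\dd\nu_k=-\int\Delta\Phi_k\dd\nu_k
=n+2\,\frac{\int(|\nabla P_k|^2-P_k\Delta P_k)P_k^{-2}F_k^k\dd y}{\int F_k^k\dd y}.
\]
The right-hand side is bounded in $k$. Indeed, the factor multiplying $F_k^k$ in the numerator is bounded on $D$, and (\ref{eq:tail}) controls the complement of $D$. By Markov's inequality, there is a constant $L$ such that
\[
G_k=\{x\in\sqrt k\,D:|\nabla\Phi_k(x)|\le L\}
\]
satisfies $\nu_k(G_k)\ge1/2$ for large $k$. If $k\ge\varepsilon^{-2}$, the unit ball around any point of $G_k$ lies in $\sqrt k\,D'$. Taylor's formula and (\ref{eq:hess}) then bound $\Phi_k(x+z)-\Phi_k(x)$ from below by a constant, which is (\ref{eq:flat}).
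\end{proof}

\begin{theo}\label{th:dir}
Let $P$ be a non-constant polynomial. There is a unit vector $v\in V(P)$, which maximizes $|P_*|$ on the unit sphere, such that $\partial_vQ\equiv0$ for every polynomial $Q$ with $Q(X)$ independent of $P(X)$.
\end{theo}

\begin{proof}
Let $W$ be the sum of the spaces $V(Q)$ over all such $Q$. Choose finitely many of them, $Q_1,\ldots,Q_m$, with $W=V(Q_1)+\cdots+V(Q_m)$, and put $S=Q_1^2+\cdots+Q_m^2$. Since each $Q_j(X)$ is independent of $P(X)$, we have $\int S\dd\nu_k=\E S(X)$ for all $k$.

Fix a small $\varepsilon>0$, and let $\omega_n$ be the volume of the unit ball. By (\ref{eq:flat}) and Fubini's theorem,
\[
\int_{G_k}\int_{|z|\le1}S(x+z)\dd z\dd\nu_k(x)\le\frac{\omega_n}{c}\int S\dd\nu_k=\frac{\omega_n}{c}\,\E S(X).
\]
As $\nu_k(G_k)\ge1/2$, there are points $x_k\in G_k$ for which $\int_{|z|\le1}S(x_k+z)\dd z$ is bounded. By Lemma \ref{le:transl}, any limit point of the bounded sequence $x_k/\sqrt k$ lies in each $V(Q_j)^\perp$, and hence in $W^\perp$. It also lies within distance $\varepsilon$ of $\mathcal M$. Since $\varepsilon$ is arbitrary and $\mathcal M$ is compact, $W^\perp$ meets $\mathcal M$. Thus $W^\perp$ contains a unit vector $v$ that maximizes $|P_*|$.

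It remains to check that $v\in V(P)$. Let $v'$ be the projection of $v$ on $V(P)$. Since $\partial_uP\equiv0$ implies $\partial_uP_*\equiv0$, we have $P_*(v')=P_*(v)\ne0$. If $|v'|<1$, then $|P_*(v'/|v'|)|>|P_*(v)|$, which is impossible. Hence $v=v'$.
\end{proof}

In the presence of symmetry, one such direction is enough to give the full conclusion.

\begin{theo}\label{th:sym}
Let $P$ and $Q$ be non-constant polynomials such that $P(X)$ and $Q(X)$ are independent.

\textup{(a)} If $P$ is invariant under a group $\mathcal G$ of orthogonal transformations which acts irreducibly on $V(P)$, then $P$ and $Q$ are unlinked.

\textup{(b)} If $P$ is a symmetric function of $x_1,\ldots,x_n$, then one of $P,Q$ is a polynomial in the sample mean, and the other is unchanged when a common constant is added to all observations. In particular, they are unlinked.
\end{theo}

\begin{proof}
(a) Let $W$ be as in the previous proof. If $R(X)$ is independent of $P(X)$ and $g\in\mathcal G$, then $R(gX)$ is independent of $P(gX)=P(X)$. Hence $W$ is $\mathcal G$-invariant, and so is $V(P)\cap W^\perp$. The latter space is non-zero by Theorem \ref{th:dir}, so it equals $V(P)$. Thus $V(P)\perp V(Q)$.

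(b) Theorem \ref{th:dir}, with the roles of $P$ and $Q$ exchanged, shows that $V(P)\ne\R^n$. So $V(P)$ is a non-zero proper subspace which is invariant under permutations. The only such subspaces are the line spanned by $\mathbf 1=(1,\ldots,1)$ and the hyperplane $\mathbf 1^\perp$, and both are irreducible. By (a), $V(Q)$ is contained in the other one.
\end{proof}

\begin{example}\label{ex:plane}
If $P$ is a polynomial in a single linear form, then $V(P)$ is at most a line, and Theorem \ref{th:sym}(a) with the trivial group gives (\ref{eq:U}) for every $Q$. For $n\le2$, Theorem \ref{th:dir} shows that this is the only case that can occur with non-constant $Q$. Thus (\ref{eq:U}) holds for $n\le2$.
\end{example}

\begin{example}
For $n\ge3$ and $m\ge2$, the polynomials that are independent of the sample central moment $n^{-1}\sum_i(X_i-\bar X)^m$ are exactly the polynomials in $\bar X$.
\end{example}

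\begin{example}
If $V(Q)=\R^n$, then no non-constant polynomial is independent of $Q(X)$. This applies, for instance, to the determinant of a square matrix with independent standard normal entries.
\end{example}

\section{Pairwise independence and the covariance representation}\label{sec5}

If several polynomials are pairwise unlinked, then their spaces (\ref{eq:V}) are mutually orthogonal, and the polynomials are mutually independent. The U-conjecture would therefore have given a positive answer to the following question, which makes no reference to coordinates: \textit{are pairwise independent polynomials in a normal vector always mutually independent?} The construction of Section \ref{sec2} shows that they are not.

\begin{theo}\label{th:three}
There are three homogeneous polynomials of degree $4$ in $36$ independent standard normal variables which are pairwise independent but not mutually independent.
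\end{theo}

\begin{proof}
Take further independent standard normal vectors $U_{11},\ldots,U_{18}$ in $\R^2$, and put
\begin{align*}
Y^*&=Y+\tfrac12|U_{11}|^2+\ip{U_{12}}{U_{14}}-\tfrac12|U_{15}|^2,\\
Z^*&=\tfrac12|U_{12}|^2+\ip{U_{11}}{U_{13}}-\tfrac12|U_{16}|^2-\tfrac12|U_{17}|^2+\ip{U_{17}}{U_{18}}.
\end{align*}
We show that the squares of $Y^*$, $Z$ and $Z^*$ have the required property. For $|s|,|t|,|r|<1/2$, formulae (\ref{eq:mgf}) and (\ref{eq:pair}) give
\[
\E\,\mathrm{e}^{sY^*+tZ+rZ^*}=\frac1{(1+s)h(s)a(s,t)a(s,r)}\cdot\frac1{h(t)a(t,s)}\cdot\frac1{h(r)a(r,s)}.
\]
The signs of $s$, $t$ and $r$ affect only the first, second and third factor, respectively. Averaging over these signs, we get
\[
\Psi(s,t,r):=\E[\cosh(sY^*)\cosh(tZ)\cosh(rZ^*)]=J_s(t,r)K(t,s)K(r,s),
\]
where
\begin{equation}\label{eq:J}
J_s(t,r)=\frac12\sum_{\sigma=\pm s}\frac1{(1+\sigma)h(\sigma)}\cdot\frac1{a(\sigma,t)}\cdot\frac1{a(\sigma,r)}.
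\end{equation}
Now $J_s(t,0)=K(s,t)/(1-s^2)$ and $K(0,s)=1/(1-s^2)$. By Lemma \ref{le:K},
\[
\Psi(s,t,0)=\Psi(s,0,t)=\frac1{(1-s^2)^2H(s)}\cdot\frac1{H(t)}.
\]
As in the proof of Theorem \ref{th:main}(a), it follows that $|Y^*|$ is independent of $|Z|$, and also of $|Z^*|$. The forms $Z$ and $Z^*$ have no variable in common, so they are independent as well.

Mutual independence would imply $\Psi(s,t,t)\Psi(s,0,0)=\Psi(s,t,0)\Psi(s,0,t)$, that is,
\[
J_s(t,t)J_s(0,0)=J_s(t,0)^2 .
\]
This is the case of equality in the Cauchy--Schwarz inequality for the two-term sum (\ref{eq:J}), whose weights are positive. It requires $a(s,t)a(-s,0)=a(-s,t)a(s,0)$. The difference of these two products is $-2st^2$, which does not vanish for $st\neq0$.
\end{proof}

\begin{application}\label{ap:cov}
By Theorem \ref{th:main}, $\Cov[Y^4,Z^2]=0$. We compute the individual terms of (\ref{eq:cov}) for this pair. Only derivatives in the common variables $U_1,U_2$ contribute, so both functions may be replaced by their conditional expectations given $U_1,U_2$. Put $\xi_i=|U_i|^2/2$, $i=1,2$. These variables are standard exponential, so that (\ref{eq:stein}) holds with
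\[
w(x)=x,\qquad \pi_1(x)=x-1,\qquad \pi_2(x)=x^2-4x+2 .
\]
The calculation in Lemma \ref{le:mgf} gives
\[
\E[\mathrm{e}^{sY}\mid U_1,U_2]=\frac{\mathrm{e}^{s\xi_1+s^2\xi_2}}{h(s)},\qquad
\E[\mathrm{e}^{tZ}\mid U_1,U_2]=\frac{\mathrm{e}^{t\xi_2+t^2\xi_1}}{h(t)}.
\]
Hence
\[
\E[Z^2\mid U_1,U_2]=8+2\pi_1(\xi_1)+\pi_2(\xi_2),
\]
and $g(\xi_1,\xi_2)=\E[Y^4\mid U_1,U_2]$ satisfies $\partial^2g/\partial\xi_2^2=24$. As a function of $U_i$, the polynomial $\pi_j(\xi_i)$ has degree $2j$ and is orthogonal to all polynomials of lower degree. Thus only $T_2$ and $T_4$ can be non-zero. By (\ref{eq:stein}),
\[
T_4(Y^4,Z^2)=\E[\pi_2(\xi_2)g(\xi_1,\xi_2)]=24\,\E[\xi_2^2]=48,
\]
and consequently $T_2(Y^4,Z^2)=-48$. For an unlinked pair both terms would vanish. Here the covariance is zero because terms of different orders cancel.
\end{application}

Finally, we show that Theorem \ref{th:sym}(b) does not extend to vector observations.

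\begin{application}\label{ap:wishart}
Let $\mathbf X_1,\mathbf X_2,\mathbf X_3$ be a random sample from a $10$-variate normal law with arbitrary mean and identity covariance matrix, and let
\[
S=\sum_{i=1}^3(\mathbf X_i-\bar{\mathbf X})(\mathbf X_i-\bar{\mathbf X})^{\mathsf T}.
\]
Helmert's orthogonal transformation gives $S_{jk}=\ip{U_j}{U_k}$, where $U_1,\ldots,U_{10}$ are independent standard normal vectors in $\R^2$. By Theorem \ref{th:main}, the statistics
\[
(S_{11}+2S_{24}-S_{55}-S_{77}+2S_{79})^2\qquad\text{and}\qquad(S_{22}+2S_{13}-S_{66}-S_{88}+2S_{8,10})^2
\]
are independent and cannot be unlinked. Both are symmetric functions of the three observations.
\end{application}

\section*{Appendix}

\textit{Proof of Lemma \ref{le:transl}.} Write $Q=Q_0+\cdots+Q_q$, where $Q_i$ is homogeneous of degree $i$, and put
\[
N_j=\{v:\partial_vQ_i\equiv0\text{ for all }i>j\},\qquad j=0,1,\ldots,q .
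\]
Then $N_q=\R^n$ and $N_0=V(Q)^\perp$. All norms on the polynomials of degree at most $q$ are equivalent, so the hypothesis says that the coefficients of $z\mapsto Q(x_k+z)$ are bounded. We show by downward induction on $j$ that $\dist(x_k,N_j)$ is bounded. This is trivial for $j=q$.

Suppose that it holds for some $j\ge1$, and let $x_k'$ be the projection of $x_k$ on $N_j$. Since $x_k-x_k'$ is bounded, the coefficients of $z\mapsto Q(x_k'+z)$ are also bounded. For $i>j$ we have $Q_i(x_k'+z)=Q_i(z)$. The homogeneous part of degree $j-1$ of $z\mapsto Q(x_k'+z)$ is therefore $Q_{j-1}+\partial_{x_k'}Q_j$, and so $\partial_{x_k'}Q_j$ has bounded coefficients. The linear map $v\mapsto\partial_vQ_j$, restricted to $N_j$, has kernel $N_{j-1}$. Hence $\dist(x_k',N_{j-1})$ is bounded, and so is $\dist(x_k,N_{j-1})$. The case $j=0$ is the assertion. \qed

\begin{thebibliography}{99}

\bibitem{APP} Afendras, G., Papadatos, N. and Papathanasiou, V. (2011). An extended Stein-type covariance identity for the Pearson family with applications to lower variance bounds. \textit{Bernoulli} \textbf{17} 507--529.

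\bibitem{BB} Bhandari, S.K. and Basu, A. (2006). On the unlinking conjecture of independent polynomial functions. \textit{J. Multivariate Anal.} \textbf{97} 1355--1360.

\bibitem{BD} Bhandari, S.K. and DasGupta, S. (1994). Unlinking theorem for symmetric convex functions. In \textit{Multivariate Analysis and Its Applications}. IMS Lecture Notes Monogr. Ser. \textbf{24}.

\bibitem{Craig} Craig, A.T. (1943). Note on the independence of certain quadratic forms. \textit{Ann. Math. Statist.} \textbf{14} 195--197.

\bibitem{Harge} Harg\'e, G. (2005). Characterization of equality in the correlation inequality for convex functions, the U-conjecture. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{41} 753--765.

\bibitem{HH} Hong, H.-J. and Hu, Z.-C. Unlinking theorem for symmetric quasi-convex polynomials. arXiv preprint.

\bibitem{Hor} H\"ormander, L. (1983). \textit{The Analysis of Linear Partial Differential Operators II}. Berlin: Springer.

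\bibitem{HK} Houdr\'e, C. and Kagan, A. (1995). Variance inequalities for functions of Gaussian variables. \textit{J. Theoret. Probab.} \textbf{8} 23--30.

\bibitem{HP} Houdr\'e, C. and P\'erez-Abreu, V. (1995). Covariance identities and inequalities for functionals on Wiener and Poisson spaces. \textit{Ann. Probab.} \textbf{23} 400--419.

\bibitem{KLR} Kagan, A.M., Linnik, Yu.V. and Rao, C.R. (1973). \textit{Characterization Problems in Mathematical Statistics}. New York: Wiley.

\bibitem{Kal} Kallenberg, O. (1991). On an independence criterion for multiple Wiener integrals. \textit{Ann. Probab.} \textbf{19} 483--485.

\bibitem{Laha} Laha, R.G. (1956). On the stochastic independence of two second-degree polynomial statistics in normally distributed variates. \textit{Ann. Math. Statist.} \textbf{27} 790--796.

\bibitem{MNPP} Malicet, D., Nourdin, I., Peccati, G. and Poly, G. (2016). Squared chaotic random variables: New moment inequalities with applications. \textit{J. Funct. Anal.} \textbf{270} 649--670.

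\bibitem{RS} Rosi\'nski, J. and Samorodnitsky, G. (1999). Product formula, tails and independence of multiple stable integrals. In \textit{Advances in Stochastic Inequalities}. Contemp. Math. \textbf{234} 169--194.

\bibitem{UZ} \"Ust\"unel, A.S. and Zakai, M. (1989). On independence and conditioning on Wiener space. \textit{Ann. Probab.} \textbf{17} 1441--1453.

\end{thebibliography}

\end{document}
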